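# Resolving the singularities of three-dimensional Alexandrov spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact three-dimensional Alexandrov space of curvature $\ge\kappa$ which is a manifold without boundary. We show that its metric is a uniform limit of smooth Riemannian metrics with $\sec\ge\kappa$, invariant under all isometries of $X$. This extends Spindeler's resolution of circle quotients of $4$-manifolds and solves the smoothing problem for compact spaces of dimension three.

## Introduction

A Gromov–Hausdorff limit of closed Riemannian $n$-manifolds with $\sec\ge\kappa$ is an Alexandrov space with $\operatorname{curv}\ge\kappa$. If it is compact and has dimension $n$, it is a topological manifold by Perelman's stability theorem. The smoothing problem asks for the converse. This holds for $n=2$ by Alexandrov [Al] and fails for $n\ge5$ by Kapovitch [Ka].

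In dimension three, smoothings have been constructed for spaces with explicitly known singular strata. Spindeler [Sp] treated $M^4/\mathsf S^1$, where $M$ is closed, simply connected and nonnegatively curved and the action has isolated fixed points. He obtained positively curved approximations of this quotient and of its two fold branched covers along singular closed curves. For negative curvature bounds his estimate loses a factor equal to the largest order of a finite isotropy group. Dyatlov [Dy] had resolved some related quotients. Nonnegatively curved polyhedral spaces were smoothed by Lebedeva, Matveev, Petrunin and Shevchishin [LMPS] in dimension three, and recently by Bamler and Cabezas-Rivas [BC] in all dimensions. Simon's Ricci flow from singular spaces [Si] takes an approximating sequence as its input.

Our main theorem needs neither a group action nor an assumption on the singular set, and it does not change the curvature bound.

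**Theorem A.** *Let $\kappa\in\mathbb R$ and let $(X,d)$ be a compact three-dimensional Alexandrov space with $\operatorname{curv}\ge\kappa$ which is a topological manifold without boundary. Then there are a smooth structure and smooth Riemannian metrics $g_n$ on $X$ such that*

* *(a) $\sec_{g_n}\ge\kappa$ and $d_{g_n}\to d$ uniformly;*
* *(b) every isometry of $(X,d)$ is an isometry of every $g_n$.*

*If $\kappa=0$ and $\pi_1(X)$ is finite, one can achieve $\sec_{g_n}>0$.*

The manifold hypothesis is necessary, so the theorem characterizes the compact noncollapsed limits in dimension three. It contains both parts of Spindeler's resolution theorem (see Section 3.3). For the remaining spaces we obtain:

**Corollary B.** *The metric of every compact three-dimensional Alexandrov space with $\operatorname{curv}\ge\kappa$ is a uniform limit of Riemannian orbifold metrics with $\sec\ge\kappa$, singular only at the boundary and at the finitely many non-manifold points.*

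The singular set of $X$ may be dense, so it cannot be resolved stratum by stratum. We smooth all of $X$ at one small scale. The resulting error in the curvature bound is not small, but on average it is small *relative to the curvature nearby*. Where $X$ is far from flat, this is achieved with Ricci flows coming out of blow-ups. Where $X$ is almost flat, we linearize the Alexandrov condition (Chapter 2). In Chapter 3 we show that the Ricci flow turns the averaged bound into a pointwise one. A conformal change then recovers the exact constant.

Several ideas are borrowed. Cones are smoothed as convex hypersurfaces, as in [Sp] and [LMPS]. The gluing lemma uses the method of Cheeger and Gromov (see [KL], and [F] for linear error bounds). Controlling negative curvature by integration against conjugate heat solutions goes back to [BCW]. Our pinching functions come from Chen [Ch] and Simon [Si], and Lemma 3.4 ends with a case of Lipschitz–volume rigidity [Li].

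## 1 Background from Alexandrov spaces and Ricci flow

Throughout, $X$ is as in Theorem A, $G$ is its compact isometry group, and $X/r$ is $X$ with distances divided by $r$. We write $|pq|$ for distances and $R$ for scalar curvature. Constants $C$ may change from line to line. For pointed sequences we pass to subsequences freely, and $o(\cdot)$, $O(\cdot)$ are uniform on bounded sets.

### 1.1 Alexandrov spaces

We assume the basic theory [BGP], volume comparison and convergence, and the segment inequality [CC]. We also use the Lang–Schroeder–Sturm inequality [LS]: for vectors $\xi_j$ in a tangent cone and $m_j\ge0$,
$$\sum m_jm_k\langle\xi_j,\xi_k\rangle\ge0.\tag{1.1}$$

Fix $v>0$ with $\mathcal H^3(B(x,\rho))\ge v\rho^3$ for $x\in X$ and $\rho\le1$. A *blow-up* is a limit of $(X/r_i,x_i)$ with $r_i\to0$. It is a nonnegatively curved manifold without boundary and satisfies this volume bound for all $\rho$. It *splits* if it has a factor $\mathbb R$. The spaces of directions of $X$ are $2$-spheres.

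**Lemma 1.1.** *If $x_i\to p$ and $|px_i|/r_i\to\infty$, every limit of $(X/r_i,x_i)$ splits. If $T_pX$ does not split, the orbit $Gp$ is finite.*

*Proof.* The spaces $(X/|px_i|,p)$ converge to the cone $T_pX$. So there are $z_i$ with $|x_iz_i|/|px_i|\to1$ and $\tilde\angle px_iz_i\to\pi$. At scale $r_i$, shortest paths from $x_i$ to $p$ and $z_i$ converge to a line. If $Gp$ is infinite, apply this to $x_i\in Gp\setminus\{p\}$, with $r_i$ so small that the limit is $T_pX$. ∎

### 1.2 Ricci flows with nonnegative curvature

Besides the standard theory [CLN] we use three results.

* **(R1)** [SS, Theorems 4.1, 5.1] A complete $n$-manifold with bounded nonnegative curvature operator and unit balls of volume $\ge v$ has a nonnegatively curved Ricci flow with $|Rm|\le A_0/t$ for a time $T_0$. Here $A_0,T_0$ depend only on $n,v$. If $\operatorname{vol}B(x,\rho)\ge v\rho^n$ for all $\rho$, this bound is preserved and $T_0=\infty$. Complete flows of bounded curvature are unique [CZ].
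* **(R2)** (Hamilton) If $|Rm|\le A/t$, then $d_s\le d_t+C(A)\sqrt t$ for $s\le t$.
* **(R3)** [TY, Theorem 1.1] Two complete conformal Ricci flows on a Riemann surface agree if their area measures converge weakly, as $t\to0$, to the same nonatomic Radon measure.

Let $\mathcal F$ be the class of complete three-dimensional flows $(N,g(t))_{t>0}$ with $\sec\ge0$, $|Rm|\le A_0/t$ and $\operatorname{vol}B_t(x,\rho)\ge v\rho^3$ for all $\rho$. Such a flow has an *initial space* $(N,d_0)$ with $d_t\le d_0\le d_t+C\sqrt t$. The class is compact under pointed smooth convergence, and initial spaces converge along with the flows.

By the soul theorem $N\cong\mathbb R^3$. If the initial space contains a line, so does every time slice, and the flow is the product of $\mathbb R$ with a surface flow. Otherwise $\sec>0$ by the strong maximum principle. By Hamilton's Harnack inequality, $tR$ is nondecreasing.

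The next lemma is a special case of a recent theorem of Flower, Lee and Schulze [FLS]. We include a short proof.

**Lemma 1.2.** *An isometry between the initial spaces of two complete surface flows with $0\le R\le C/t$ is an isometry at all times. The same holds for split flows in $\mathcal F$.*

*Proof.* In conformal coordinates the flows are $e^{2u_t}|dz|^2$ and $e^{2\tilde u_t}|dz|^2$, where $u_t\uparrow u$ and $\tilde u_t\uparrow\tilde u$ as $t\downarrow0$. By volume convergence, the initial area measures have densities $e^{2u}$ and $e^{2\tilde u}$. Let $w$ be the isometry. Comparing lengths of curves shows that $e^{u-\tilde u\circ w}$ is an upper gradient of $w$. Comparing areas shows that its square is the volume derivative of $w$. So $w$ is a $W^{1,2}_{\rm loc}$ homeomorphism with $\|dw\|^2\le|\det dw|$, hence conformal or anticonformal. Now (R3) applies.

In the second statement either both flows are flat, or the line factors are unique and the first statement applies. ∎

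**Lemma 1.3.** *Every split blow-up is the initial space of a flow in $\mathcal F$. So is every $T_pX$, with a flow invariant under $\operatorname{Iso}(\Sigma_pX)$.*

*Proof.* It suffices to approximate the space, equivariantly in the second case, by smooth manifolds of bounded nonnegative curvature with volume constant $v/2$. We then take a limit of their flows (R1).

A split blow-up is $\mathbb R\times Z$, where $Z$ is a plane. By [Al], $Z$ is a possibly degenerate convex surface in $\mathbb R^3$. Smoothed parallel surfaces converge to it and have bounded curvature. They have the same recession cone, hence the same total curvature and asymptotic area ratio.

By [Al], $\Sigma_pX$ is a limit of smooth spheres of curvature $\ge1$. Their flows converge to a flow $k(t)$ of curvature $>1$ with initial space $\Sigma_pX$ (compare [Ri]). It is invariant by Lemma 1.2. Each $k(t)$ embeds as a smooth convex surface in $\mathbb S^3$ [Po], uniquely up to congruence [dCW]. So the cone over $k(t)$ is a convex cone in $\mathbb R^4$ on which the group acts orthogonally, fixing an interior direction. It is the graph of an invariant convex Lipschitz function. Radial mollification gives the approximants. ∎

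### 1.3 The gluing lemma

Fix constants $i_0,C_0$ and a large $L$. Let $Y=X/r$ with $r$ small, and let $\varepsilon_0$ be small in terms of $i_0,C_0,L$. A *model at $x\in Y$* is a Riemannian $3$-manifold $(N,g)$ with a Borel map $\iota:B(x,20L)\to N$ such that:

* the ball $B(\iota x,30L)$ is relatively compact, and on it the injectivity radius is $\ge i_0$ and $|\nabla^jRm|\le C_0$ for $j\le30$;
* $|pq|-C_0\le|\iota p\,\iota q|\le|pq|+\varepsilon_0$, and the image of $\iota$ is $\varepsilon_0$-dense in $B(\iota x,10L)$.

Its *translate* by $\gamma\in G$ is $(N,g,\iota\gamma^{-1})$. It is *$e$-close* to a model $(N',g',\iota')$ based within $3L$ of $x$ if there is an embedding $\psi:B(\iota x,5L)\to N'$ with
$$\|\psi^*g'-g\|_{C^{20}}\le e,\qquad |\psi\iota p\ \iota'p|\le e\quad\text{for }p\in B(x,4L).$$

**Lemma 1.4.** *Choose a model $(N_x,g_x,\iota_x)$ at every $x\in Y$. Suppose it is $e(x)$-close, with $e(x)\le\varepsilon_0$, to all translates of chosen models based within $3L$ of $x$. Then there are a closed Riemannian $G$-manifold $(M,g)$ and embeddings $j_x:B(\iota_xx,L)\to M$ with*
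$$\|j_x^*g-g_x\|_{C^5}\le Ce(x).$$
*The map $\Psi(x)=j_x\iota_xx$ has $1$-dense image and is equivariant up to an error $1$. Moreover $\big||\Psi p\,\Psi q|-|pq|\big|\le C'(1+|pq|/L)$, with $C'$ independent of $L$.*

*Proof.* Let $\phi$ be smooth, equal to $1$ on $[0,i_0/8]$, equal to $0$ on $[i_0/2,\infty)$, and with $\phi'<0$ in between. For a model put
$$E(z)=\phi(|z\,\iota(\cdot)|)\in L^2(Y).$$
The $\iota$-preimage of a ball of radius $a\ge4\varepsilon_0$ contains a ball of radius $a/2$. Hence $E$ has bounded derivatives on $B(\iota x,5L)$ and satisfies $|E(z)-E(z')|\ge c\min\{1,|zz'|\}$. Its image therefore has a tubular neighborhood of definite radius $10s$, where we take $s\ll\inf|E|$.

Let $\pi$ be the nearest point projection, $Q(w)$ the orthogonal projection to the normal space at $\pi(w)$, and $\hat g=(E^{-1}\pi)^*g$. For $e$-close models, $E'\psi-E=O(e)$ in $C^{15}$. So their $\pi$, $Q$ and $\hat g$ differ by $O(e)$ in $C^{10}$.

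Choose a maximal $s'$-separated set in $Y$, with $s'\ll s$ fixed. Index the translates of its models by $\alpha$, using the product of Haar and counting measure. Put $c_\alpha=E_\alpha\iota_\alpha x_\alpha$, and let $U$ be the $s/10$-neighborhood of these points. Take radial bump functions supported in $B(c_\alpha,s)$ and equal to $1$ on $B(c_\alpha,s/2)$. Normalize them to a partition of unity $\chi_\alpha$ on $U$; its derivatives are uniformly bounded. Indices which occur at the same point have base points at most $C(i_0,C_0)$ apart, since the supports of their $c_\alpha$ meet.

Let $\bar\pi=\int\chi_\alpha\pi_\alpha$, and let $\bar Q$ be the spectral projection of $\int\chi_\alpha Q_\alpha$ for the spectrum near $1$. Define
$$M=\{w\in U:\bar Q(w)(w-\bar\pi(w))=0\},\qquad g=\int\chi_\alpha\hat g_\alpha\Big|_M.$$
Both are $G$-invariant. Near $E_x(B(\iota_xx,L))$ the defining equation is an $O(e(x))$-perturbation of $w=\pi_x(w)$. By the implicit function theorem, $M$ is there a normal graph of size $O(e(x))$. This defines $j_x$ and shows that $M$ is a closed manifold.

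Finally, $\Psi p$ is within $1$ of $j_x\iota_xp$ for $|xp|\le L/2$, and points with nearby $\Psi$-images are at bounded distance, again by the supports. Cutting shortest paths in $Y$ and in $M$ into pieces of length $L/4$ gives the distance estimate. ∎

## 2 Linearization at flat space

We show that an almost flat Alexandrov space agrees to first order with a linearized metric satisfying the same curvature bound. We then show that Ricci flows respect this linearization.

### 2.1 Linear flows

For a symmetric $2$-tensor field $h$ and a continuous vector field $V$ on $\mathbb R^3$ put
$$Ih(x,y)=\int_0^1h_{x+a(y-x)}(y-x,y-x)\,da,\qquad \Gamma V(x,y)=2\langle V(x)-V(y),x-y\rangle .$$
The squared distance of $\delta+bh$ is $|x-y|^2+bIh+O(b^2)$. We call the functions $\Gamma V$ *trivial*. For smooth $V$ we have $\Gamma V=I(\mathcal L_V\delta)$. Also
$$\Gamma V(x,e_j)-\Gamma V(x,0)=-2V_j(x)-2\langle V(e_j),x-e_j\rangle+2\langle V(0),x\rangle.\tag{2.1}$$
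Since a tetrahedron is infinitesimally rigid, (2.1) shows that locally uniform limits of trivial functions are trivial.

Let $\mathcal K(h)$ be the symmetric tensor for which $\mathcal K(n,n)$ is the first variation of the sectional curvature of $n^\perp$. It is divergence free, and it vanishes exactly when $h$ is a Lie derivative of $\delta$. The linearized Ricci tensor satisfies $\operatorname{Ric}'_{11}=\mathcal K_{22}+\mathcal K_{33}$, and $-2\operatorname{Ric}'(h)-\Delta h$ is a Lie derivative.

Fix $\chi\in C_c^\infty(1,2)$ with $\int\chi=1$. For a continuous function $D(x,y)$ and $w\in\mathbb R^3$ define a distribution by
$$\langle H_D(\cdot,w),\varphi\rangle=-\iint a^{-1}D(x,x+aw)\,\partial_a[\varphi(x+aw)\chi(a)]\,dx\,da .$$
It depends continuously on $D$. Integration by parts gives $H_{Ih}(x,w)=h_x(w,w)$, and hence $H_{\Gamma V}=\mathcal L_V\delta$.

**Lemma 2.1.** *Let $b_i\to0$, and let $\Phi_i,\Phi_i'$ be maps from a set to $\mathbb R^3$, the images of $\Phi_i$ being asymptotically dense. Suppose that, for a continuous $D$,*
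$$|\Phi_i'p-\Phi_i'q|^2=|\Phi_ip-\Phi_iq|^2+b_iD(\Phi_ip,\Phi_iq)+o(b_i).$$
*Then $D=\Gamma V$ is trivial, and $\Phi_i'=A_i(\Phi_i+b_iV\circ\Phi_i)+o(b_i)$ for rigid motions $A_i$. If the squared distances merely agree up to $O(b_i)$, then $\Phi_i'=A_i\Phi_i+O(b_i)$.*

*Proof.* Choose four points whose $\Phi_i$-images converge to $0,e_1,e_2,e_3$. Up to a rigid motion, the position of any fifth point is a smooth function of the squared distances between the five. Expand this function to first order. ∎

A *linear flow* is a smooth solution of $\partial_th=-2\operatorname{Ric}'(h)$ on $\mathbb R^3\times(0,1]$ with $\mathcal K(h)\ge-C$ and $|\partial^jh(1)|\le C_je^{C|x|}$ for all $j$.

**Lemma 2.2.** *For a linear flow the limit $D_h=\lim_{t\to0}Ih(t)$ exists, and $|Ih(t)-D_h|\le C(\rho)\sqrt t$ on $B_\rho\times B_\rho$. The linear flows with given constants form a compact set, on which $D_h$ depends continuously. If $D_h-D_{h'}=\Gamma V$, then $V$ is smooth and $h(1)-h'(1)=\mathcal L_V\delta$.*

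*Proof.* The tensor $\hat{\mathcal K}=\mathcal K+C\delta$ is nonnegative, divergence free and solves the heat equation. By Widder's theorem it is the Gaussian convolution of its initial trace. This trace is a measure of mass $\le Ce^{C\rho}$ on $B_\rho$, by the bound at time $1$. Compactness follows.

Let $\zeta$ be a cutoff function equal to $1$ on $B_{\rho+1}$. At every time,
$$\int_{\{x_2=c\}}\zeta\hat{\mathcal K}_{22}=\int_{\{x_2<c\}}\hat{\mathcal K}_{2j}\partial_j\zeta\le C .$$
Use this at time $t/2$ and convolve with the heat kernel. It follows that $\hat{\mathcal K}_{22}(t)$ has integral $\le Ct^{-1/2}$ over every segment in $B_\rho$ parallel to $e_1$. The same holds for $\hat{\mathcal K}_{33}$ and in every orthonormal frame. Hence $|\partial_tIh|\le Ct^{-1/2}$, which gives the first two assertions.

In the last one, $h(t)-h'(t)\to\mathcal L_V\delta$ as distributions. So $\mathcal K(h)$ and $\mathcal K(h')$ have the same initial trace and coincide. Thus $h-h'$ is constant in time. The field $V$ is smooth because its second derivatives are combinations of first derivatives of $\mathcal L_V\delta$. ∎

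### 2.2 Almost flat Alexandrov spaces

Let $\beta_a(x)$ be the infimum of all $\varepsilon$ for which there is a *chart* $B(x,a)\to\mathbb R^3$, $x\mapsto0$, whose distortion is $\le\varepsilon a$ and whose image is $\varepsilon a$-dense in $B_a$. Put $\beta=\sup_{a\le1}\beta_a$.

Let $(Y_i,x_i)$ be rescalings $X/r_i$ with $r_i\to0$, or initial spaces of flows in $\mathcal F$. We assume
$$\operatorname{curv}Y_i\ge\kappa_i,\qquad b_i\to0,\qquad\kappa_i/b_i\to\bar\kappa,\qquad\beta_1(y)\le b_ie^{\Lambda|x_iy|}\ \text{ for all }y.\tag{2.2}$$
An *expansion with coefficient $D$* is a sequence of maps $\Phi_i$ which realize a convergence $(Y_i,x_i)\to(\mathbb R^3,0)$ and satisfy
$$|pq|^2=|\Phi_ip-\Phi_iq|^2+b_iD(\Phi_ip,\Phi_iq)+o(b_i).$$

**Proposition 2.3.** *Under (2.2) a subsequence has an expansion with coefficient $D_h$, where $h$ is a linear flow with $\mathcal K(h)\ge\bar\kappa$. The constants of $h$ depend only on $\Lambda$ and a bound for $|\bar\kappa|$.*

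*Proof.* **Step 1: coordinates.** Any limit of $Y_i$ is flat and has Euclidean volume growth, so it is $\mathbb R^3$. Take unit charts at points converging to the lattice $\frac1{10}\mathbb Z^3$. By Lemma 2.1, neighboring charts differ by rigid motions, up to an error $Ce^{C\rho}b_i$ within $B(x_i,\rho)$. The product of these motions around a lattice square is the identity up to the same error.

Normalize the charts along a comb-shaped spanning tree. Each other edge closes a loop which is filled by $O(\rho^2)$ squares, so all neighboring charts now agree up to $Ce^{C\rho}b_i$. Let $\Phi_i(p)$ be given by the nearest chart. Subdividing shortest paths in $Y_i$ and segments in $\mathbb R^3$ gives, for fixed $\rho$ and large $i$,
$$\big||pq|-|\Phi_ip-\Phi_iq|\big|\le Ce^{C\rho}b_i\quad\text{on }B(x_i,\rho).\tag{2.3}$$
Put $D_i(p,q)=(|pq|^2-|\Phi_ip-\Phi_iq|^2)/b_i$. Then $|D_i|\le Ce^{C\rho}(|pq|+b_i)$.

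**Step 2: comparison.** Hinge comparison and the expansion of the law of cosines in $\kappa_i$ give
$$2\langle\log_py,\log_pz\rangle\le|py|^2+|pz|^2-|yz|^2-\tfrac{\kappa_i}3\omega_p(y,z)+o(b_i),\tag{2.4}$$
where $\omega_p(y,z)=|(\Phi_iy-\Phi_ip)\wedge(\Phi_iz-\Phi_ip)|^2$. Let $\mu$ be a finitely supported probability measure whose image has barycenter $\Phi_ip$. Integrate (2.4) and use (1.1). The Euclidean terms cancel, and we obtain
$$2\int D_i(p,\cdot)\,d\mu-\iint D_i\,d\mu\,d\mu\ \ge\ \frac{\bar\kappa}3\iint\omega_p\,d\mu\,d\mu-o(1).\tag{2.5}$$

**Step 3: equicontinuity.** Choose $o_0,\dots,o_3$ with images converging to $0,e_1,e_2,e_3$. Replace $\Phi_i$ by $\Phi_i+b_iV_i$, where $V_i(p)$ has coordinates $\frac12(D_i(p,o_0)-D_i(p,o_j))$. This preserves (2.3), and hence (2.5). By the computation (2.1), $D_i(p,o_j)-D_i(p,o_0)$ is now an affine function of $\Phi_ip$ with bounded coefficients, up to $o(1)$.

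Fix $\rho$ and a small $a>0$, and let $i$ be large. Let $p,p',z\in B(x_i,\rho)$ with $|pp'|\le a$, and put $\varphi=D_i(p,\cdot)-D_i(p',\cdot)$. Choose $q_0,\dots,q_3$ whose images span a simplex in which the barycentric coordinates $m_j$ are $\ge1/5$ on $B_{2\rho}$.

Let $\mu$ be a probability measure on $\{z,q_0,\dots,q_3\}$ with mass $\ge1/10$ at each $q_j$ and barycenter $\Phi_ip$. Changing its masses by $O(\sqrt a)$ gives $\tilde\mu$ such that $(1-\sqrt a)\delta_{p'}+\sqrt a\,\tilde\mu$ has barycenter $\Phi_ip$. Insert this measure into (2.5). The right side and $D_i(p,p')$ are $O(a)$, so $\int\varphi\,d\mu\ge-O(\sqrt a)$. Exchanging $p$ and $p'$ gives $\int\varphi\,d\mu=O(\sqrt a)$.

Apply this to $\mu_0=\sum m_j(p)\delta_{q_j}$ and to $\mu_0+\frac1{10}(\delta_z-\sum m_j(z)\delta_{q_j})$. We find
$$\varphi(z)=\sum m_j(z)\varphi(q_j)+O(\sqrt a).$$
So $\varphi$ is affine up to $O(\sqrt a)$. Since $\varphi(o_j)-\varphi(o_0)$ and $\varphi(p)$ are $O(a)$, it follows that $\varphi=O(\sqrt a)$.

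By Arzelà–Ascoli, $\Phi_i$ is an expansion with a continuous coefficient $D$, and $|D|\le Ce^{C\rho}$ on $B_\rho\times B_\rho$. This $D$ satisfies (2.5) without the error term.

**Step 4: the limit is Riemannian.** Let $m$ divide a shortest path from $p$ to $q$ in the ratio $a:(1-a)$. Then $|pm|^2/a+|mq|^2/(1-a)=|pq|^2$, while for the Euclidean images "$\ge$" holds. In the limit,
$$D(x,m)/a+D(m,y)/(1-a)\le D(x,y)\quad\text{for }m=(1-a)x+ay .$$
The reverse inequality is (2.5) for a measure with two atoms. So equality holds.

Let $D^t(x,y)$ be the average of $D(x+z,y+z)$ over $z$ with respect to the heat kernel at time $t$. It satisfies the same equality and (2.5). Put $h^t=H_{D^t}$. This function is smooth in $x$ and continuous in $(x,w)$, and it solves the heat equation.

The equality says that $U(x,a)=D^t(x,x+aw)/a$ satisfies $U(x,a+a')=U(x,a)+U(x+aw,a')$. Hence the distribution $\partial_aU$ depends only on $x+aw$, so it equals $h^t(x+aw,w)$. Therefore $U(x,a)=\int_0^ah^t(x+uw,w)\,du$.

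In particular $a^{-2}D^t(x+ay,x+az)\to h^t(x,z-y)$ as $a\to0$, and $q=h^t(x,\cdot)$ is even and $2$-homogeneous. Applying (2.5) to the four points $x\pm ay$, $x\pm az$ gives
$$2q(y)+2q(z)\ge q(y+z)+q(y-z).$$
Substituting $y\pm z$ for $y,z$ gives the reverse inequality. So $q$ is a quadratic form, and $D^t=Ih^t$.

The left side of (2.5) vanishes on trivial functions. After adding a Lie derivative we may therefore use linearized normal coordinates at a given point. In these,
$$Ih^t(y,z)=-\tfrac13Rm'(y,z,z,y)+O(|y|^5+|z|^5).$$
Applying (2.5) to small triangles centered at the origin yields $\mathcal K(h^t)\ge\bar\kappa$.

**Step 5: the flow.** Put $h(t)=h^1+2\int_t^1\operatorname{Ric}'(h^s)\,ds$. Then $h(t)-h^t$ is a Lie derivative, so $h$ is a linear flow with $\mathcal K(h)\ge\bar\kappa$. The difference $D-D_h$ is a limit of trivial functions, hence equals some $\Gamma V$. Replace $\Phi_i$ by $\Phi_i+b_iV\circ\Phi_i$. ∎

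The next lemma shows that the linearization detects the distance from flat space.

**Lemma 2.4.** *Assume (2.2) with $\beta$ in place of $\beta_1$ and with $\bar\kappa=0$. If there is an expansion with trivial coefficient, then $\beta(x_i)=o(b_i)$.*

*Proof.* We may assume that the coefficient is $0$ and $\Phi_ix_i=0$. Let $a_i\in(0,1]$ be arbitrary. We show $\beta_{a_i}(x_i)=o(b_i)$.

Any two points $y,z$ of a bounded set are atoms of definite mass of a measure with barycenter $0$. Integrating (2.4) at $p=x_i$ against this measure, and using (1.1), shows that (2.4) is an equality up to $o(b_i)$. Let $y'$ be the point at distance $a_i|x_iy|$ from $x_i$ on the chosen shortest path to $y$. Monotonicity of comparison angles gives
$$a_i^{-2}|y'z'|^2=|\Phi_iy-\Phi_iz|^2+o(b_i).$$
The spaces $Y_i/a_i$ satisfy (2.2), so they have an expansion $\Phi_i'$. The points $\Phi_i'y'$ are asymptotically dense, so by Lemma 2.1 its coefficient is trivial. We may again assume that it is $0$.

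Fix $\lambda\in(0,1)$. Every $\lambda$-ball in $Y_i/a_i$ centered within $3$ of $x_i$ has a chart whose distortion and density are $C\lambda b_i$. By Lemma 2.1 at scale $\lambda$, this chart agrees with $\Phi_i'$ up to a rigid motion and an error $C\lambda b_i+o(b_i)$. On pairs at distance $\ge\lambda$, the distortion of $\Phi_i'$ is $o(b_i)$. Hence $\beta_{a_i}(x_i)\le C\lambda b_i+o(b_i)$. Let $\lambda\to0$. ∎

### 2.3 Almost flat Ricci flows

**Lemma 2.5.** *Suppose the initial spaces of flows $(N_i,g_i(t))\in\mathcal F$ satisfy (2.2). Then there is a linear flow $h$ with $\mathcal K(h)\ge0$ such that the normal coordinates of $g_i(1)$ at $x_i$ are an expansion with coefficient $D_h$. In these coordinates $g_i(1)=\delta+b_ih(1)+o(b_i)$ in $C^\infty_{\rm loc}$.*

*Proof.* Assume first that
$$R(y,1)\le Cb_ie^{\Lambda|x_iy|}.\tag{2.6}$$
The Harnack inequality gives $R(y,t)\le R(y,1)/t$. By Shi's estimates, $(g_i(t)-\delta)/b_i$ subconverges smoothly to a linear flow $h$ with $\mathcal K(h)\ge0$.

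The function $\zeta=(\rho^2-d_t^2(x_i,\cdot))_+^2$ is nondecreasing in $t$, and $\Delta\zeta\ge-13\rho^{-2}\zeta$ by Laplacian comparison. For large $i$ we have $R\le1/(2t)$ on its support, so
$$\frac d{dt}\int R\zeta\,dV_t\ge-\Big(\frac{13}{\rho^2}+\frac1{2t}\Big)\int R\zeta\,dV_t .$$
Thus $R(t)$ has integral $O(b_it^{-1/2})$ on bounded sets. Now $-\partial_td_t$ is at most the integral of $R$ along a shortest path, and $dV_1\le dV_t$. The segment inequality therefore gives $\|d_0-d_t\|_{L^1}=O(b_i\sqrt t)$ on bounded sets of pairs. Since $d_0\ge d_t$, Lemma 2.2 shows that
$$E_i(p,q)=b_i^{-1}\big(d_0^2(p,q)-|p-q|^2\big)-D_h(p,q)$$
satisfies $E_i\ge-o(1)$ and $E_i\to0$ in $L^1_{\rm loc}$. We must show that $E_i\to0$ locally uniformly.

Let $\Phi_i$ be an expansion from Proposition 2.3, with coefficient $D$. Choose $q_0,\dots,q_3$ near the vertices of a large simplex with $E_i(q_j,q_k)\to0$. After a rigid motion, $\Phi_i\to\mathrm{id}$ and $\Phi_iq_j=q_j+O(b_i)$. For $p$ well inside the simplex, $w=\Phi_ip-p$ satisfies
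$$2\langle w,p-q_j\rangle+|w|^2\ge-Cb_i\quad\text{for all }j.$$
This forces $|w|\le Cb_i$. So $V_i=(\Phi_i-\mathrm{id})/b_i$ is locally bounded, and $E_i=\Gamma V_i+D-D_h+o(1)$.

Given bounded sequences $p,q$, choose $p',q'$ at distance $o(1)$ from them such that $E_i(p',q')\to0$ and $E_i(p',\cdot),E_i(q',\cdot)\to0$ in $L^1_{\rm loc}$. Then
$$E_i(p,z)-E_i(p',z)=2\langle V_i(p)-V_i(p'),p-z\rangle+o(1),$$
and the negative part of the left side tends to $0$ in $L^1_{\rm loc}$. Hence $V_i(p)-V_i(p')\to0$, and likewise for $q$. Thus $E_i(p,q)\to0$.

It remains to prove (2.6). Suppose $m_i=b_i^{-1}\sup_yR(y,1)e^{-\Lambda|x_iy|}\to\infty$. Let $y_i$ attain half of the supremum, and put $\sigma_i=R(y_i,1)\le C$. Then
$$R(z,1)\le2\sigma_ie^{\Lambda|y_iz|},\qquad\beta_1(z)\le(2\sigma_i/m_i)e^{\Lambda|y_iz|}.$$
By Proposition 2.3 the initial spaces based at $y_i$ converge to $\mathbb R^3$, so $\sigma_i\to0$. The same proposition gives an expansion with coefficient $0$ for the normalization $\sigma_i$. The first part of the proof, applied to $(y_i,\sigma_i)$, produces a linear flow $h$ for which $D_h$ is trivial by Lemma 2.1. Lemma 2.2 gives $\mathcal K(h(1))=0$. But the linearized scalar curvature of $h(1)$ at the origin is $1$, a contradiction. ∎

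## 3 Resolving the singularities of $X$

### 3.1 Resolution on average

For a Riemannian metric put $\ell=(\kappa-\min\sec)^+$, a function on the manifold.

**Proposition 3.1.** *There is $A_1$ with the following property. For every $\eta>0$ there are $r\le\eta$, a closed Riemannian $G$-manifold $M$ and a map $\Psi:X\to M$ such that:*

* *(a) $|Rm|\le A_1r^{-2}$, $|\nabla Rm|\le A_1r^{-3}$ and $\sec\ge-\eta r^{-2}$;*
* *(b) $\Psi$ has $r$-dense image, is equivariant up to $r$, and $\big||\Psi p\,\Psi q|-|pq|\big|\le\eta|pq|+A_1r$;*
* *(c) $\int\ell u\le\eta\int(1+|Rm|)u$ for every $u>0$ with $|\nabla\log u|\le1/(\eta r)$.*

*Proof.* The constants $i_0,C_0$ are those of the time $1$ slices in $\mathcal F$. Fix $L\gg1/\eta$ and $\Lambda=2/\eta+6$. On $Y=X/r$ put
$$b(x)=\sup_y\max\{\beta(y),r^2\}\,e^{-\Lambda|xy|}.$$
This function is $G$-invariant, and $\log b$ is $\Lambda$-Lipschitz. For each integer $n$ we choose a scale $r=r_n$ and models on $Y$. We then show that large $n$ suffice.

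**Step 1: the models.** Arguing by contradiction from Proposition 2.3, we find $\theta_n\le1/n$ with the following property. Whenever $b(x)\le\theta_n$, there are a linear flow $h$ and a map $\iota:B(x,n)\to\mathbb R^3$ such that $\iota x=0$, the image is $1/n$-dense in $B_{n/2}$, and
$$\mathcal K(h)\ge\frac{\kappa r^2}{b(x)}-\frac1n,\qquad\big||pq|^2-|\iota p-\iota q|^2-b(x)D_h(\iota p,\iota q)\big|\le\frac{b(x)}n .$$
The constants of $h$ are independent of $n$. At such points we use the *linear model* $(B_{100L},\delta+b(x)h(1),\iota)$.

A *flow model of accuracy $\varepsilon$* at $x$ is $(N,g(1),\iota)$, where the flow is in $\mathcal F$ and $\iota$ is an $\varepsilon$-Gromov–Hausdorff approximation from $B(x,1/\varepsilon)$ to the corresponding ball of the initial space. By compactness of $\mathcal F$ and Lemma 1.2 there is $\varepsilon_n\le\theta_n/n$ such that two flow models of accuracy $\varepsilon_n$, based within $3L$ of each other, are $\theta_n/n$-close if one of them splits.

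By Lemmas 1.1 and 1.3, each $p\in X$ has constants $a_p>0$ and $\rho_p$ such that, for all small $r$, every $x\in X$ with $\rho_pr\le|px|\le a_p$ has a split flow model of accuracy $\varepsilon_n$. If $T_pX$ splits we can take $\rho_p=0$. By compactness and Lemma 1.1, split models of this accuracy exist outside the $\rho r$-neighborhood of a finite invariant set $P$, where $P$ and $\rho$ do not depend on $r$.

Near $p\in P$ we use the invariant flow on $T_pX$, chosen equivariantly along each orbit, with $\iota=\log_p$. Any two choices of $\log_p$ differ by $o(r)$ at scale $r$. Choose $r_n\le\theta_n/n$ so small that these models have accuracy $\varepsilon_n$ and that they and their translates are mutually $\theta_n/n$-close. We use flow models at all points with $b(x)>\theta_n$.

**Step 2: neighboring models are $o(b)$-close as $n\to\infty$.** Consider a sequence of pairs of models based within $3L$ of each other. For two flow models the claim holds by construction. Otherwise $b\to0$ at both base points, and the two values are comparable.

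Along a subsequence, each of the two models then has the form
$$g=\delta+bh(1)+o(b),\qquad\iota\text{ an expansion with coefficient }D_h,\tag{3.1}$$
for a linear flow $h$. For linear models this is the compactness in Lemma 2.2. For flow models it is Lemma 2.5. Indeed $\varepsilon_n=o(b)$ and $be^{\Lambda/(2\varepsilon_n)}\to\infty$, so the initial spaces satisfy (2.2) with a fixed multiple of $b$.

Use the same normalization $b$ for both models, and arrange $\iota'-\iota\to0$ by rigid motions. By Lemma 2.1, $D_h-D_{h'}=\Gamma V$ and $\iota'=A_n(\iota+bV\circ\iota)+o(b)$ with $A_n\to\mathrm{id}$. By Lemma 2.2, $V$ is smooth and $h(1)-h'(1)=\mathcal L_V\delta$. So $\psi=A_n(\mathrm{id}+bV)$ proves the claim.

Lemma 1.4 now gives $M$ and $\Psi$, with $e=o(b)$. After scaling back they satisfy (a) and (b). At the present scale,
$$\sec\ge\kappa r^2-o(1)\,b(x)\quad\text{on }B(\Psi x,2).\tag{3.2}$$

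**Step 3: the curvature controls $b$.** Call $y$ a *peak* if $b(y)\le2\max\{\beta(y),r^2\}$. We claim that there is $C$, independent of $n$, such that at all peaks and for large $n$,
$$b(y)\le C\int_{B(\Psi y,1)}(r^2+|Rm|).\tag{3.3}$$
Suppose this fails along peaks $y_n$. Then $r^2=o(b)$, so $b(y_n)\le2\beta(y_n)$.

If $b(y_n)$ is bounded below, the flow models converge to a flow which is flat on an open set at time $1$, hence flat. So $(Y,y_n)\to\mathbb R^3$. By volume comparison the same holds at all smaller scales, and $\beta(y_n)\to0$. This is a contradiction.

If $b(y_n)\to0$, we have (3.1) with $\mathcal K(h)\ge0$ and $\mathcal K(h(1))=0$ near the origin. Then $\mathcal K(h)\equiv0$, so $D_h$ is trivial. Lemma 2.4 gives $\beta(y_n)=o(b(y_n))$, again a contradiction.

For any $x$, a point $y$ attaining half of the supremum in $b(x)$ is a peak, and $b(x)\le2b(y)e^{-\Lambda|xy|}$. So (3.2) and (3.3) give, for $w\in M$,
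$$(\kappa r^2-\min\sec)^+(w)\le o(1)\int_M(r^2+|Rm|)(z)\,e^{-\Lambda|wz|/2}\,dz .$$
Multiply by $u(w)\le u(z)e^{|wz|/\eta}$ and integrate over $w$. Since $\sec\ge-1$, we have $\int e^{-3|wz|}dw\le C$. Scaling back gives (c). ∎

### 3.2 A Ricci flow on $X$

Let $\mathcal M$ be the curvature operator, normalized so that its eigenvalues are twice the principal sectional curvatures. In an evolving frame,
$$(\partial_t-\Delta)\mathcal M=\mathcal M^2+\mathcal M^\#.$$
For a symmetric matrix with eigenvalues $\lambda\le\mu\le\nu$, the associated ODE is $\dot\lambda=\lambda^2+\mu\nu$ and its permutations. Put $f_k=\lambda+\mu+\nu+k\lambda$. For $n\ge2$ define
$$F_n=\min_{0\le j\le n}2^{-j}f_{j/4}.$$
This is a minimum of linear functions, and it is Lipschitz. For every symmetric $S$,
$$F_n(S)\ge2^{-n}|S|-C_n\lambda^-,\qquad|S|\le C(\operatorname{tr}S-2F_n(S)).\tag{3.4}$$
For the first inequality, compare $S$ with $S+\lambda^-I\ge0$. For the second, the terms $j=0,1,2$ show that $\operatorname{tr}S-2F_n$ dominates $-\operatorname{tr}S$, $-\lambda/4$ and $\frac5{12}\operatorname{tr}S$.

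**Lemma 3.2.** *Along a Ricci flow, $S=\mathcal M-2\kappa I$ satisfies*
$$(\partial_t-\Delta)F_n(S)\ge-C_n|\kappa|(1+|S|)$$
*in the sense of distributions.*

*Proof.* We have $(\partial_t-\Delta)S=S^2+S^\#+O(|\kappa|(1+|S|))$. By concavity it suffices to show $\dot f_k\ge0$ for the ODE whenever $k=j/4$ realizes the minimum. This is clear if $k=0$ or $\mu\nu\ge0$.

Otherwise $\mu<0<\nu$, and minimality gives $f_{k-1/2}=2f_{k-1/4}-f_k\ge0$. We compute
$$\dot f_k=\nu(f_0+k\mu)+(k+1)\lambda^2+\mu^2+\lambda\mu .$$
If $f_0+k\mu\ge0$ we are done. If not, then $\nu\le(k+2)|\lambda|$ and $f_0+k\mu\ge f_k\ge-|\lambda|/2$. Hence $\dot f_k\ge k\lambda^2/2$. ∎

Apply Proposition 3.1 with $\eta_i\to0$. Let $g_i(t)$ be the Ricci flow on $M_i$ starting from the resulting metric at time $r_i^2$. Let $T_i\le1$ be maximal such that on $[r_i^2,T_i]$
$$|Rm|\le\frac At,\qquad\operatorname{Ric}\ge-\frac1{8t},\qquad\operatorname{vol}B_t(x,\sqrt t)\ge\frac v2t^{3/2}.\tag{3.5}$$

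We now fix $A$. Rescaled by $r_i$, the initial metrics subconverge to nonnegatively curved spaces at bounded distance from blow-ups of $X$. These have the same asymptotic cones as the blow-ups, so they satisfy $\operatorname{vol}B(x,\rho)\ge v\rho^3$. By the doubling time estimate and (R1), the limit flows satisfy $|Rm|\le A/(2t)$ for some $A=A(A_0,A_1)\ge2A_0$. With this choice,
$$T_i/r_i^2\to\infty .$$
Shi's estimates and (a) give $|\nabla Rm|\le Ct^{-3/2}$ on $[r_i^2,T_i]$.

**Lemma 3.3.** *For each $n$ and all large $i$, on $M_i\times[r_i^2,T_i]$,*
$$F_n(S)\ge-C_n\big(\eta_i+|\kappa|t(1+|S|)+r_i^{1/2}t^{-5/4}\big).$$

*Proof.* Fix $(x,t)$, drop the index $i$, and put $\sigma=r^{1/2}t^{1/4}\le\sqrt t$. Let $u$ solve $-\partial_su=\Delta u-Ru$ on $[r^2,t]$ and have total mass $1$, with $u(t)$ proportional to $e^{-d_t(x,\cdot)/\sigma}$.

For $\phi=\log u$, Bochner's formula gives
$$(-\partial_s-\Delta)|\nabla\phi|^2\le2\langle\nabla\phi,\nabla|\nabla\phi|^2\rangle-4\operatorname{Ric}(\nabla\phi,\nabla\phi)-2\langle\nabla\phi,\nabla R\rangle .$$
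So $m(s)=\max|\nabla\phi|$ satisfies $-m'\le m/(4s)+Cs^{-3/2}$. Integrating,
$$m(r^2)\le(t/r^2)^{1/4}\sigma^{-1}+C/r\le C/r .$$
Thus (c) applies to $u(r^2)$ when $i$ is large.

Write $\langle f\rangle_s=\int fu\,dV_s$. By (c) and the first inequality of (3.4), $\langle F_n\rangle_{r^2}\ge-C_n\eta$. The average $\langle\operatorname{tr}S\rangle_s$ is nondecreasing, since $R$ is a supersolution of the heat equation. Lemma 3.2 and the second inequality of (3.4) give
$$\tfrac d{ds}\langle F_n\rangle_s\ge-C_n|\kappa|\big(1+\langle\operatorname{tr}S\rangle_t-2\langle F_n\rangle_s\big).$$
Hence $\langle F_n\rangle_t\ge-C_n(\eta+|\kappa|t(1+\langle|S|\rangle_t))$.

Finally, volume comparison gives $\langle d_t(x,\cdot)\rangle_t\le C\sigma$. So the averages at time $t$ differ from the values at $x$ by at most $C_nt^{-3/2}\sigma=C_nr^{1/2}t^{-5/4}$. ∎

In particular $R\ge-C-Cr_i^{1/2}t^{-5/4}$. Also $R\ge-6\eta_ir_i^{-2}$ by (a) and the maximum principle. Integrating the better of these two bounds gives
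$$dV_t\le e^{Ct+o(1)}\,dV_{r_i^2}.\tag{3.6}$$

**Lemma 3.4.** *Let $\tau_i\le T_i$ and $r_i^2/\tau_i\to0$. Suppose $(X/\sqrt{\tau_i},x_i)\to Y$, and suppose the flows $\tau_i^{-1}g_i(\tau_it)$, based at $\Psi_ix_i$, converge to a flow $(N,g(t))_{0<t\le1}$ with $\sec\ge-C$. Then the $\Psi_i$ induce an isometry between $Y$ and the initial space $(N,d_0)$.*

*Proof.* By (b), the rescaled initial metrics converge to $Y$. We first show that any limit of their volume measures is $\le\mathcal H^3$.

Choose $\lambda_i$ with $r_i\ll\lambda_i\ll\min\{\sqrt{\tau_i},r_i/\sqrt{\eta_i}\}$. By (a), $\lambda_i$-balls in $M_i$ have at most $1+o(1)$ times the Euclidean volume. Apply Fubini's theorem to the pairs $(x,z)\in X\times M_i$ with $|\Psi_ix\,z|\le\lambda_i$. This bounds the volume of a subset of $M_i$ by that of a small neighborhood of the corresponding subset of $X$, divided by the least volume ratio of the $\lambda_i$-balls there, up to a factor $1+o(1)$. That ratio is bounded below everywhere. By Bishop–Gromov it is close to $1$ near points converging to a regular point of $Y$. So the limit measure is absolutely continuous, with density $\le1$ almost everywhere. The same argument shows that initial balls of bounded radius $\rho$ have volume $\le C\rho^3$.

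We now work with the rescaled flows, and write $d_*$ for the initial distance. By (R2), $d_*\le d_t+C\sqrt t$. So the $d_t$-neighborhood of radius $\sqrt t$ of a $d_*$-ball of radius $\sqrt t$ lies in a $d_*$-ball of radius $C\sqrt t$. By (3.6) it has volume $\le Ct^{3/2}$ at time $t$. The ball is connected, so the volume bound in (3.5) shows that its $d_t$-diameter is $\le C\sqrt t$. Hence $d_t\le C(d_*+\sqrt t)$.

Letting first $i\to\infty$ and then $t\to0$, we obtain a bijection $f:N\to Y$ with
$$|fz\,fz'|\le d_0(z,z')\le C|fz\,fz'| .$$
By (3.6) and volume convergence, $\mathcal H^3(f^{-1}K)\le\mathcal H^3(K)$ for compact $K$.

Let $z$ be a regular point of $(N,d_0)$. Suppose $z_k\to z$ and $d_0(z,z_k)\ge(1+2a)\rho_k$, where $\rho_k=|fz\,fz_k|$ and $a>0$. The disjoint balls $B(z,(1+a)\rho_k)$ and $B(z_k,a\rho_k)$ are both mapped into $B(fz,(1+a)\rho_k)$. The first has almost Euclidean volume and the second has volume $\ge c\rho_k^3$. This contradicts Bishop's inequality.

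So the Lipschitz map $f^{-1}$ has pointwise Lipschitz constant $\le1$ almost everywhere. By the segment inequality it is $1$-Lipschitz. ∎

**Proposition 3.5.** *There is a $G$-invariant Ricci flow $g(t)$, $0<t\le T$, on $X$ with $|Rm|\le A/t$ and $d_t\to d$ uniformly. It satisfies*
$$\sec\ge\kappa-C_1t(1+|R|),\tag{3.7}$$
*and $\sec\ge0$ if $\kappa=0$.*

*Proof.* Suppose $T_i\to0$. Rescale by $T_i$ at points where (3.5) has an equality at time $T_i$. By Lemma 3.3 the limit flow has $F_n(\mathcal M)\ge0$ for every $n$, hence $\sec\ge0$. By Lemma 3.4 its initial space is a blow-up of $X$. So its balls have volume $\ge v\rho^3$, and $|Rm|\le A_0/t$ by (R1). All inequalities in (3.5) are then strict in the limit, a contradiction.

Thus $T_i\ge T>0$ along a subsequence. The flows converge to a flow on a manifold which is closed by (3.5) and (3.6). The limit satisfies $F_n(S)\ge-C_n|\kappa|t(1+|S|)$ for every $n$. For $\kappa=0$ this gives $\sec\ge0$. In general it gives $R\ge-C$, and $\ell\le\epsilon(t)(1+|R|)$ with $\epsilon(t)\to0$ as $t\to0$.

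Choose $c_1$ with $R+c_1\ge1+|R|$. Let $\lambda\le\mu\le\nu$ be the eigenvalues of $\mathcal M$, and consider
$$\Theta=\lambda-2\kappa+a(t)(R+c_1),\qquad a(t)=\varepsilon+c_2t\le1 .$$
This function is concave in $\mathcal M$ and positive for small $t$. At a zero of $\Theta$ the ODE gives $\dot\Theta>0$ if $\mu\nu\ge0$. If $\mu<0<\nu$, then $\dot\lambda\ge\lambda\nu$ and $\dot R\ge\nu R$, so
$$\dot\Theta\ge\nu(2\kappa-ac_1)+c_2(R+c_1).$$
Here $\nu\le R+2|\lambda|\le C(R+c_1)$. So $\dot\Theta>0$ if $c_2$ is large, independently of $\varepsilon$. The maximum principle and $\varepsilon\to0$ give (3.7), after decreasing $T$.

In particular $\sec\ge-C$, and Lemma 3.4 identifies the initial space with $X$. Each $\gamma\in G$ acts isometrically on the flows $g_i$. By (b) these isometries converge to $\gamma$, which therefore preserves $g(t)$. ∎

### 3.3 Proof of Theorem A and Corollary B

For $\kappa=0$ take $g_n=g(1/n)$ for large $n$. If $\pi_1(X)$ is finite, the universal cover is compact and cannot split. The strong maximum principle then gives $\sec>0$.

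Let $\kappa\ne0$. The error term in (3.7) need not tend to $0$ along singular edges, and we remove it by a conformal change. Fix $\varepsilon>0$.

We first claim that each surface factor $Z$ of a split flow in $\mathcal F$, at time $1$, carries a smooth function with
$$\nabla^2\psi_Z\ge C_1R-2\varepsilon,\qquad\|\psi_Z\|_{C^2}\le C(\varepsilon).\tag{3.8}$$
Since $\int R\le4\pi$ and $|\nabla R|\le C$, the set $\{C_1R\ge\varepsilon\}$ is covered by at most $m=m(\varepsilon)$ unit balls centered in it. If $z$ is such a center, then $Z$ has positive curvature. By Greene and Wu [GWu] it carries a smooth, Lipschitz, strictly convex exhaustion function $\varphi$.

Compose $\varphi$ with a function whose derivative is a large constant on $\varphi(\bar B(z,1))$ and then decreases slowly to $0$. After subtracting a constant we get a compactly supported function. Its Hessian is $>C_1\sup R$ on $\bar B(z,1)$ and $>-\varepsilon/m$ everywhere. The pointed surfaces $(Z,z)$ form a compact family, so these functions can be chosen with uniform $C^2$ bounds. Their sum satisfies (3.8). On $\mathbb R\times Z$ it follows that $\operatorname{tr}_\Pi\nabla^2\psi_Z\ge C_1R-4\varepsilon$ for every plane $\Pi$.

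Put $\hat g=g(t)/t$. These metrics have bounded geometry, and as $t\to0$ their pointed limits are time $1$ slices of flows in $\mathcal F$. Fix $\rho$ large in terms of $C(\varepsilon)$. Choose a partition of unity $\chi_j$, supported in $\hat g$-balls of radius $\rho$, with $\sum(|\nabla\chi_j|+|\nabla^2\chi_j|)\le C/\rho$.

By compactness there is $c>0$ such that, for small $t$, each of these balls has one of two properties:

* it is as close as we wish to a ball in a split slice, in which case we let $\psi_j$ be the transplanted function (3.8);
* it has $\sec_{g(t)}\ge c/t$, in which case we put $\psi_j=0$.

By (3.7), for $\rho$ large and then $t$ small, $\psi=\sum\chi_j\psi_j$ satisfies
$$\sec_{g(t)}(\Pi)+\operatorname{tr}^{\hat g}_\Pi\nabla^2\psi\ge\kappa-7\varepsilon .$$
Its $C^2(\hat g)$-norm is bounded independently of $t$. Averaging over $G$ preserves both properties. The invariant metric $e^{-2t\psi}g(t)$ has sectional curvature
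$$e^{2t\psi}\big(\sec_{g(t)}(\Pi)+\operatorname{tr}^{\hat g}_\Pi\nabla^2\psi+O(t)\big)\ge\kappa-8\varepsilon$$
for small $t$, and its distance converges to $d$. Since $\kappa\ne0$, multiplication by a constant $1+O(\varepsilon)$ restores the bound $\kappa$. Letting $\varepsilon\to0$ proves Theorem A. ∎

*Proof of Corollary B.* Double the space along its boundary, if there is one. If the result has non-manifold points, pass to its orientable two fold cover branched over them. This cover is a manifold and an Alexandrov space with the same curvature bound [GG]. The original space is thus the quotient of a space as in Theorem A by a finite group of isometries. Take the quotients of the invariant metrics $g_n$. ∎

Finally we recover Spindeler's theorem. His quotient $M^4/\mathsf S^1$ is a simply connected, nonnegatively curved Alexandrov $3$-manifold, so Theorem A gives his part (a). Its two fold cover branched along a singular closed curve is a nonnegatively curved Alexandrov $3$-manifold with finite fundamental group ([GW]; see [Sp, §2.5]). Dividing the metrics $g_n$ on this cover by the covering involution gives his part (b).

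## Bibliography

[Al] A. D. Alexandrov, *Intrinsic geometry of convex surfaces*, Chapman & Hall, 2006.

[BC] R. Bamler, E. Cabezas-Rivas, work on Petrunin's smoothing conjecture for polyhedral spaces (2026), as reported in [FLS].

[BCW] R. Bamler, E. Cabezas-Rivas, B. Wilking, The Ricci flow under almost non-negative curvature conditions, *Invent. Math.* 217 (2019).

[BGP] Yu. Burago, M. Gromov, G. Perelman, A. D. Alexandrov spaces with curvature bounded below, *Russian Math. Surveys* 47 (1992).

[CC] J. Cheeger, T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, *Ann. of Math.* 144 (1996).

[Ch] B.-L. Chen, Strong uniqueness of the Ricci flow, *J. Differential Geom.* 82 (2009).

[CLN] B. Chow, P. Lu, L. Ni, *Hamilton's Ricci flow*, AMS, 2006.

[CZ] B.-L. Chen, X.-P. Zhu, Uniqueness of the Ricci flow on complete noncompact manifolds, *J. Differential Geom.* 74 (2006).

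[dCW] M. do Carmo, F. Warner, Rigidity and convexity of hypersurfaces in spheres, *J. Differential Geom.* 4 (1970).

[Dy] S. Dyatlov, The sectional curvature remains positive when taking quotients by certain nonfree actions, arXiv:0710.3912.

[F] C. Fefferman, S. Ivanov, Y. Kurylev, M. Lassas, H. Narayanan, Reconstruction and interpolation of manifolds I, *Found. Comput. Math.* 20 (2020).

[FLS] L. Flower, M.-C. Lee, F. Schulze, Uniqueness of Ricci flows from singular initial data, arXiv:2611.06814.

[GG] F. Galaz-García, L. Guijarro, On three-dimensional Alexandrov spaces, *IMRN* (2015).

[GW] K. Grove, B. Wilking, A knot characterization and 1-connected nonnegatively curved 4-manifolds with circle symmetry, *Geom. Topol.* 18 (2014).

[GWu] R. Greene, H. Wu, $C^\infty$ convex functions and manifolds of positive curvature, *Acta Math.* 137 (1976).

[Ka] V. Kapovitch, Regularity of limits of noncollapsing sequences of manifolds, *GAFA* 12 (2002).

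[KL] B. Kleiner, J. Lott, Locally collapsed 3-manifolds, *Astérisque* 365 (2014).

[Li] N. Li, Lipschitz-volume rigidity in Alexandrov geometry, *Adv. Math.* 275 (2015).

[LMPS] N. Lebedeva, V. Matveev, A. Petrunin, V. Shevchishin, Smoothing 3-dimensional polyhedral spaces, arXiv:1411.0307.

[LS] U. Lang, V. Schroeder, Kirszbraun's theorem and metric spaces of bounded curvature, *GAFA* 7 (1997).

[Po] A. V. Pogorelov, *Extrinsic geometry of convex surfaces*, AMS, 1973.

[Ri] T. Richard, Canonical smoothing of compact Aleksandrov surfaces, *Ann. Sci. ÉNS* 51 (2018).

[Si] M. Simon, Ricci flow of almost non-negatively curved three manifolds, *J. Reine Angew. Math.* 630 (2009).

[Sp] W. Spindeler, $\mathsf S^1$-actions on 4-manifolds and fixed point homogeneous manifolds of nonnegative curvature, arXiv:1510.01548.

[SS] F. Schulze, M. Simon, Expanding solitons with non-negative curvature operator coming out of cones, *Math. Z.* 275 (2013); arXiv:1008.1408.

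[TY] P. Topping, H. Yin, Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces, *Proc. London Math. Soc.* (2024); arXiv:2306.08398.
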